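\documentclass[10pt]{article}
\usepackage{amsthm,amssymb,amsmath,mathtools,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\RG}{\mathbf{RG}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\In}{\mathrm{In}}

\title{A computational threshold for independent transversals and list colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph of maximum degree $\Delta$ whose vertices are partitioned into classes of size at least $q$ has an independent transversal when $q\ge 2\Delta$, and its independent transversals are connected by one-vertex swaps when $q\ge 2\Delta+1$. Buys, Kang, and Ozeki, and later Wdowinski, asked when the associated Markov chain mixes rapidly. We show that there is a separate threshold at $e\Delta$. If every vertex has at most $m$ neighbors in each class, then $q\ge e\Delta+O(m)$ implies polynomial mixing time and an FPRAS for the number of independent transversals. For $\Delta\ge3$ and $2\le q\le e\Delta-2$, the mixing time can be exponential and approximate counting is NP-hard, already with $m=1$. This locates, up to an additive constant, the computational threshold for list colorings and correspondence colorings of color degree $\Delta$. With no restriction on $m$, we prove rapid mixing for $q\ge5\Delta$, and we show that $q=2\Delta+1$ is insufficient for every $\Delta\ge3$.
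\end{abstract}

\section{Introduction}

Throughout, $G$ is a graph on vertex set $V$, and $\cV=\{V_1,\ldots,V_n\}$ is a partition of $V$ into \emph{classes}. We write $N(v)$ for the neighborhood of $v$ and $c(v)$ for the index of its class.

An \emph{independent transversal} of $(G,\cV)$ is an independent set with exactly one vertex in each class. Edges inside a class have no effect on this notion, so we delete them and assume that every class is independent. The \emph{reconfiguration graph} $\RG(G,\cV)$ joins two independent transversals when they differ in exactly one class. Haxell \cite{Hax} proved that an independent transversal exists if $G$ has maximum degree $\Delta$ and all classes have size at least $2\Delta$, which is optimal \cite{ST}. One more vertex per class gives connectivity.

\begin{thm}[\cite{BKO,Wdo}]\label{thm:conn}
If $G$ has maximum degree at most $\Delta$ and $|V_i|\ge2\Delta+1$ for all $i$, then $\RG(G,\cV)$ is nonempty and connected.
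\end{thm}

This is due to Buys, Kang, and Ozeki \cite{BKO}. Wdowinski \cite{Wdo} derived it from a topological Hall theorem for reconfigurations. A main motivation in both papers is random sampling. Consider the \emph{Glauber dynamics}, which picks a vertex of $V$ uniformly at random and swaps it into the current transversal if the result is independent. Theorem \ref{thm:conn} says that this chain converges to the uniform distribution, and both papers ask when it does so in polynomial time.

Recent progress concerns the diameter of $\RG(G,\cV)$. Hajebi and Haxell \cite{HH} showed that it is polynomial when $\Delta$ is fixed and $|V_i|\ge2\Delta+1$. Cames van Batenburg, Haxell, Kang, and Wdowinski \cite{CHKW} showed that it is at most $2n-1$ when $|V_i|\ge4\Delta$. We know of no earlier proof of rapid mixing under a condition $|V_i|\ge C\Delta$, for any constant $C$.

The best-known special case is list coloring. For a graph $H$ with a list assignment $L$, the \emph{color degree} is the largest number of neighbors of a vertex $x$ whose lists contain a given color of $L(x)$. Proper $L$-colorings are the independent transversals of an auxiliary graph whose maximum degree is the color degree. Reed and Sudakov \cite{RS} proved that, for color degree $\Delta$, lists of size $(1+o(1))\Delta$ guarantee a coloring. We determine the list size needed for sampling and counting. As usual, FPRAS stands for fully polynomial randomized approximation scheme.

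\begin{thm}\label{thm:list}
There is an absolute constant $C$ such that the following hold for list colorings with color degree at most $\Delta$.
\begin{itemize}
\item[(a)] If all lists have size at least $e\Delta+C$, then the Glauber dynamics mixes in polynomial time and the number of proper colorings has an FPRAS. Here $\Delta$ need not be bounded.
\item[(b)] Fix $\Delta\ge3$ and $2\le q\le e\Delta-2$. For lists of size $q$, the Glauber dynamics can be irreducible with exponential mixing time, and it is NP-hard to approximate the number of proper colorings, even within an exponential factor.
\end{itemize}
\end{thm}

Thus the model has a sharp computational threshold, as the hard-core model does by the theorems of Weitz \cite{Wei} and Sly \cite{Sly}. Part (a) holds for all independent transversals with classes of size at least $e\Delta+Cm$, where $m$ bounds the number of neighbors of a vertex in any one class. For arbitrary graphs we prove rapid mixing from $5\Delta$ on. In that generality we do not determine the optimal constant, which our results place between $e$ and $5$.

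Existing sampling results do not cover this setting. The mixing theorems for colorings, from Jerrum's \cite{Jer} to recent ones such as \cite{CL,Yan}, compare the number of colors with the degree of $H$. With lists of size $q$ and color degree $\Delta$, that degree can be as large as $q\Delta$. The sampling versions of the Lov\'asz local lemma \cite{Ach,JMP,LWYZZ} require, in symmetric form, that $pD^2$ be small, where $p$ is the probability of a bad event and $D$ is the dependency degree. With one event per edge of $G$, we have $p=q^{-2}$ and $D\approx2q\Delta$, so $pD^2\approx4\Delta^2$ however large $q$ is. The underlying difficulty is that a class can have all its alternative vertices blocked, by classes that are blocked in turn, and so on to unbounded depth.

We use the Bochner method for spectral gaps, developed for particle systems by Boudou, Caputo, Dai Pra, and Posta \cite{BCDP} and recently applied to the hard-core model and to colorings \cite{CL,GJMPPS}. The role of curvature is played by the number of unblocked vertices of a class, minus a multiple of $\Delta$, and this can be negative. As in Riemannian geometry (see \cite{BO}), it is enough to bound the least eigenvalue of the Laplacian plus the curvature. Our main new ingredient is such a bound. It comes from an explicit flow on the reconfiguration graph that gives a weight to every chain of blocking classes. The result is an $L^2$ substitute for the local uniformity properties introduced for colorings by Dyer and Frieze \cite{DF}. On constant functions it gives ratio estimates like those of Wanless and Wood \cite{WW}. The weights that yield the constant $e$ come from the Stein--Chen equation for the Poisson distribution \cite{Che}.

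Section \ref{sec:main} states the main theorems and sets up two spectral tools. Section \ref{sec:general} treats arbitrary graphs, and Section \ref{sec:sharp} proves the sharp upper bound. Section \ref{sec:lower} proves the matching lower bound. Section \ref{sec:appl} gives the applications to counting and coloring, and we end with open problems.

\section{Main theorems and spectral tools}\label{sec:main}

\subsection{Main theorems}

The \emph{local degree} of $(G,\cV)$ is the maximum of $|N(v)\cap V_i|$ over all $v$ and $i$. Loh and Sudakov \cite{LS} showed that classes of size $(1+o(1))\Delta$ guarantee an independent transversal when the local degree is $o(\Delta)$. Below, $\Delta$ and $m$ are positive integers.

Let $\Omega$ be the set of independent transversals. Let $\mathcal L$ be the Laplacian of $\RG(G,\cV)$, that is, its degree matrix minus its adjacency matrix, and let $\gap(G,\cV)$ be the second smallest eigenvalue of $\mathcal L$.

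\begin{thm}\label{thm:sharp}
Suppose that $(G,\cV)$ has maximum degree at most $\Delta$ and local degree at most $m$. If
\[
|V_i|\ge q\ge e\Delta+10^6m\qquad\text{for all } i,
\]
then $\gap(G,\cV)\ge\frac16\sqrt{q(q-e\Delta)}$.
\end{thm}

\begin{thm}\label{thm:general}
If $G$ has maximum degree at most $\Delta$ and $|V_i|\ge q\ge5\Delta$ for all $i$, then $\gap(G,\cV)\ge q/20$.
\end{thm}

The Glauber dynamics has transition matrix $I-\mathcal L/|V|$. So if all classes have size $q$, its spectral gap is at least $1/(20n)$ in Theorem \ref{thm:general}, and at least $\sqrt{1-e\Delta/q}/(6n)$ in Theorem \ref{thm:sharp}. For an edgeless graph it equals $1/n$. We have not optimized the constant $10^6$.

By \emph{mixing time} we mean the number of steps needed to come within total variation distance $1/4$ of the uniform distribution from every starting state.

\begin{thm}\label{thm:lower}
Fix integers $\Delta\ge3$ and $q$ with
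\[
2\le q<1+\frac{\Delta^\Delta}{(\Delta-1)^{\Delta-1}}.
\]
Consider pairs $(G,\cV)$ with maximum degree at most $\Delta$, local degree $1$, all classes of size $q$, and a connected reconfiguration graph. There is a constant $c_0>0$ such that:
\begin{itemize}
\item[(a)] for infinitely many $n$, some such pair with $n$ classes has mixing time at least $e^{c_0n}$;
\item[(b)] it is NP-hard to approximate $|\Omega|$ within a factor $e^{c_0n}$;
\item[(c)] unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time algorithm samples from $\Omega$ within total variation distance $1/4$ of uniform.
\end{itemize}
All three statements hold for pairs that come from list colorings.
\end{thm}

Since $(1+\frac1{\Delta-1})^\Delta>e$, this range includes all $2\le q\le e\Delta-2$. Since $(1+\frac1{\Delta-1})^{\Delta-1}>2$ for $\Delta\ge3$, it also includes the value $q=2\Delta+1$ of Theorem \ref{thm:conn}.

\subsection{A Bochner identity}

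For a vertex set $\sigma$ and a vertex $w$, let $b_w(\sigma)\coloneqq|N(w)\cap\sigma|$. We say that $w$ is \emph{free} at $\sigma$ if $b_w(\sigma)=0$. Let $A_i(\sigma)$ be the set of free vertices of $V_i$, and let $a_U(\sigma)$ be the number of free vertices of a set $U$. If $\sigma$ is an independent transversal of some of the classes, then $\sigma_j$ denotes its vertex in $V_j$. For $v\in A_j(\sigma)$, we write $\sigma^v$ for the result of replacing $\sigma_j$ by $v$. Note that $\sigma_j\in A_j(\sigma)$ and that $A_j(\sigma)$ does not depend on $\sigma_j$.

Norms and inner products use counting measure. For $f:\Omega\to\R$, put $\nabla_vf(\sigma)\coloneqq f(\sigma^v)-f(\sigma)$. Then
\[
\mathcal L=\sum_i\mathcal L_i,\qquad \mathcal L_if(\sigma)=-\sum_{v\in A_i(\sigma)}\nabla_vf(\sigma).
\]
The Dirichlet form $\cE(f)\coloneqq\langle f,\mathcal Lf\rangle$ is the sum of $(f(\sigma)-f(\sigma'))^2$ over the edges $\sigma\sigma'$ of $\RG(G,\cV)$.

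A \emph{swap} is a set $p=\{s,u\}$ of two vertices of one class, whose index we denote by $c(p)$. Put $N(p)\coloneqq N(s)\cup N(u)$. Let $\Omega_p$ be the set of independent transversals of the classes $V_j-N(p)$ with $j\ne c(p)$, and let $\cE_p$ be the Dirichlet form of their reconfiguration graph. Fixing an order of $s$ and $u$, define
\[
f_p(\tau)\coloneqq f(\tau\cup\{u\})-f(\tau\cup\{s\})\qquad(\tau\in\Omega_p).
\]
Thus $\cE(f)=\sum_p\|f_p\|^2$. Finally, put
\[
S(f)\coloneqq\sum_p\cE_p(f_p),\qquad R(f)\coloneqq\sum_{\sigma\in\Omega}\sum_{(u,v)}\nabla_uf(\sigma)\nabla_vf(\sigma),
\]
where $(u,v)$ runs over the ordered pairs of adjacent vertices that are both free at $\sigma$.

\begin{lem}\label{lem:bochner}
For every $f:\Omega\to\R$,
\[
\|\mathcal Lf\|^2=S(f)+\sum_p\sum_{\tau\in\Omega_p}a_{V_{c(p)}}(\tau)f_p(\tau)^2+R(f).
\]
Moreover, $R(f)\ge-2\Delta\cE(f)$.
\end{lem}

\begin{proof}
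Expand $\|\mathcal Lf\|^2=\sum_{i,j}\langle\mathcal L_if,\mathcal L_jf\rangle$. If the transversal $\tau$ outside $V_i$ is fixed, then $\mathcal L_i$ acts as the Laplacian of the complete graph on $A_i(\tau)$, so $\mathcal L_i^2=|A_i(\tau)|\mathcal L_i$ there. Hence the terms with $i=j$ give the middle sum.

For $i\ne j$, the inner product is the sum of $\nabla_uf(\sigma)\nabla_vf(\sigma)$ over $\sigma\in\Omega$, $u\in A_i(\sigma)-\{\sigma_i\}$ and $v\in A_j(\sigma)-\{\sigma_j\}$. The terms with $u$ adjacent to $v$ make up $R(f)$. In any other term, put $s=\sigma_i$ and $t=\sigma_j$. All four choices from $\{s,u\}\times\{t,v\}$ extend $\sigma-\{s,t\}$ to a member of $\Omega$. With the evident notation, the terms at the four corners of this square add up to
\[
\bigl((f_{uv}-f_{sv})-(f_{ut}-f_{st})\bigr)^2.
\]
This is the term of one edge in $\cE_{\{s,u\}}(f_{\{s,u\}})$. Summing over the squares and the ordered pairs $(i,j)$ gives $S(f)$.

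The last assertion follows from $xy\ge-(x^2+y^2)/2$ and $\sum_\sigma\sum_{u\text{ free}}(\nabla_uf(\sigma))^2=2\cE(f)$.
\end{proof}

If $\|\mathcal Lf\|^2\ge\gamma\cE(f)$ for all $f$, then every nonzero eigenvalue of $\mathcal L$ is at least $\gamma$. In the settings of Theorems \ref{thm:sharp} and \ref{thm:general}, the eigenvalue $0$ is simple by Theorem \ref{thm:conn}. So such an inequality gives $\gap(G,\cV)\ge\gamma$.

\subsection{A flow inequality}

The next lemma, a form of the ground state transformation, turns a pointwise estimate into an estimate for $\cE_p$. For a swap $p$, write $J\coloneqq\{1,\ldots,n\}-\{c(p)\}$ and $A_j^p(\tau)\coloneqq A_j(\tau)-N(p)$.

\begin{lem}\label{lem:flow}
Let $\eta>0$, and let $\theta_j:\Omega_p\to[0,\eta)$ be functions indexed by $j\in J$. Define
\[
\Out(\tau)\coloneqq\sum_{j\in J}\theta_j(\tau)|A_j^p(\tau)|,\qquad
\In(\tau)\coloneqq\sum_{j\in J}\sum_{v\in A_j^p(\tau)}\frac{\theta_j(\tau^v)}{1-\theta_j(\tau^v)/\eta}.
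\]
Then $\eta\,\cE_p(h)\ge\sum_\tau(\Out(\tau)-\In(\tau))h(\tau)^2$ for every $h:\Omega_p\to\R$.
\end{lem}

\begin{proof}
By scaling, assume $\eta=1$. Consider an edge $\tau\tau'$ whose ends differ in $V_j$, and put $T=\theta_j(\tau)$, $T'=\theta_j(\tau')$. The inequality $(x-y)^2\ge(1-r)x^2+(1-1/r)y^2$ holds for all $r>0$. With $r=(1-T)/(1-T')$, it gives
\[
(h(\tau)-h(\tau'))^2\ge\Bigl(T-\frac{T'}{1-T'}\Bigr)h(\tau)^2+\Bigl(T'-\frac T{1-T}\Bigr)h(\tau')^2.
\]
Sum over all edges. The remaining terms of $\Out-\In$ are those with $v=\tau_j$, and they are nonpositive.
\end{proof}

\section{Proof of the bound for arbitrary graphs}\label{sec:general}

In this section, we prove Theorem \ref{thm:general}. The weight $\theta_j(\tau)$ will measure how much $\tau_j$ obstructs the class of $p$, either directly or by obstructing other classes.

\begin{lem}\label{lem:hardy-general}
Under the assumptions of Theorem \ref{thm:general}, every swap $p$ and every $h:\Omega_p\to\R$ satisfy
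\[
\cE_p(h)+\sum_\tau a_{V_{c(p)}}(\tau)h(\tau)^2\ge\Bigl(\frac{4q}7-\frac{3\Delta}5\Bigr)\|h\|^2.
\]
\end{lem}

\begin{proof}
Relabel the class of $p$ as $V_0$. Put $\lambda\coloneqq3/10$ and $\kappa\coloneqq\Delta/\lambda\le2q/3$. For $\tau\in\Omega_p$, consider the following random walk on $J\cup\{0\}$, which stops at $0$. From $j\in J$ it moves to $k$ with probability $|N(\tau_j)\cap V_k|/\kappa$. With the remaining probability, which is at least $1-\lambda$, it is killed. Let $\theta_k=\theta_k(\tau)$ be the probability of reaching $0$ from $k$. Then $\theta_0=1$, and
\[
\theta_j=\frac1\kappa\sum_k|N(\tau_j)\cap V_k|\,\theta_k\le\lambda\qquad(j\in J).
\]
We apply Lemma \ref{lem:flow} with these weights and $\eta=1$.

The class $V_k$ has at least $|V_k|-\sum_{j\in J}|N(\tau_j)\cap V_k|$ free vertices. Also, $N(p)$ has at most $2\Delta$ vertices, all in classes of weight at most $\lambda$. Multiplying by $\theta_k$ and summing gives
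\begin{equation}\label{eq:out-general}
a_{V_0}(\tau)+\Out(\tau)\ge|V_0|-2\lambda\Delta+\sum_{j\in J}\theta_j(|V_j|-\kappa).
\end{equation}

Now fix $j\in J$ and $v\in A^p_j(\tau)$. Put
\[
x\coloneqq\frac{|N(v)\cap V_0|}\Delta,\qquad y\coloneqq\frac1\kappa\sum_{w\in N(v)-V_0}\theta_{c(w)}\le\lambda^2(1-x).
\]
Run the walk of $\tau^v$ from $j$ until it reaches $0$, returns to $j$, or is killed. Let $\alpha$ be the probability of the first outcome and $\gamma$ that of the last. Then $\theta_j(\tau^v)=\alpha/(\alpha+\gamma)$. The walks of $\tau$ and $\tau^v$ differ only in their steps from $j$, so $\alpha\le\lambda x+y$. There is no step from $j$ to itself, so a walk that is not killed either steps directly to $0$ or survives a second step. Hence $\gamma\ge g\coloneqq1-\lambda x-\lambda^2(1-x)$. Therefore
\[
\frac{\theta_j(\tau^v)}{1-\theta_j(\tau^v)}=\frac\alpha\gamma\le\frac{\lambda x+y}{g}\le\frac{\lambda x}{1-\lambda}+\frac y{1-\lambda^2}.
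\]
The last step holds because the difference of its two sides is $\frac xg\bigl(\lambda^2(1-x)-\frac{\lambda y}{1+\lambda}\bigr)\ge0$. Summing over $j$ and $v$, and using that each $w$ has at most $\Delta$ neighbors, we get
\[
\In(\tau)\le\frac\lambda{1-\lambda}|V_0|+\frac\lambda{1-\lambda^2}\sum_{j\in J}\theta_j|V_j|.
\]
Together with \eqref{eq:out-general}, this yields
\[
a_{V_0}(\tau)+\Out(\tau)-\In(\tau)\ge\frac47|V_0|-\frac{3\Delta}5+\sum_{j\in J}\theta_j\Bigl(\frac{61}{91}|V_j|-\kappa\Bigr).
\]
The last sum is nonnegative because $61/91>2/3$. The result follows from Lemma \ref{lem:flow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Apply Lemma \ref{lem:hardy-general} to each $f_p$ and substitute into Lemma \ref{lem:bochner}. This gives
\[
\|\mathcal Lf\|^2\ge\Bigl(\frac{4q}7-\frac{13\Delta}5\Bigr)\cE(f)\ge\frac{9q}{175}\,\cE(f)\ge\frac q{20}\,\cE(f).\qedhere
\]
\end{proof}

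\section{Proof of the sharp upper bound}\label{sec:sharp}

In this section, we prove Theorem \ref{thm:sharp}. The following heuristic guides the proof but is not used in it. If each class has about $\kappa$ free vertices, then a vertex should have a roughly Poisson number of blockers, with mean at most $\Delta/\kappa$. This is self-consistent when $qe^{-\Delta/\kappa}\ge\kappa$, an inequality that has a solution $\kappa>\Delta$ exactly when $q>e\Delta$. Accordingly, we prove a version of Lemma \ref{lem:hardy-general} with such a $\kappa$, and we improve the loss $2\Delta$ in Lemma \ref{lem:bochner} to about $\Delta$.

The hypotheses of Theorem \ref{thm:sharp} are in force throughout this section. The claimed bound increases with $q$, so we may take $q=\min_i|V_i|$. Put
\[
\xi\coloneqq1-\frac{e\Delta}q,\qquad\kappa\coloneqq\frac qe\Bigl(1+\frac{\sqrt\xi}2\Bigr),\qquad\lambda\coloneqq\frac\Delta\kappa,\qquad\eta\coloneqq\frac1{480}.
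\]
Then $0<\lambda<1$ and $m\le10^{-6}\xi q$. From $e^{1-\lambda}\ge2-\lambda$ and $\lambda=(1-\xi)/(1+\sqrt\xi/2)$, we get
\begin{equation}\label{eq:slack}
qe^{-\lambda}-\kappa\ge\frac qe\cdot\frac{3\xi/4}{1+\sqrt\xi/2}\ge\frac{\xi q}{2e}\ge10^5m.
\end{equation}
For every swap $p$ and every $k\in\{1,\ldots,n\}$, fix a set $W_k=W_k^p\subseteq V_k-N(p)$ of size $q-2m$.

\subsection{A Poisson-type lemma}

For integers $b\ge1$, define the decreasing function
\[
\varphi(b)\coloneqq\int_0^1z^{b-1}e^{-\lambda z}\,dz,
\]
and read $b\varphi(b)$ as $0$ when $b=0$. We have $\lambda\varphi(1)=1-e^{-\lambda}$. Integration by parts gives the Stein--Chen equation
\begin{equation}\label{eq:stein}
\mathbf 1_{b=0}=e^{-\lambda}+\lambda\varphi(b+1)-b\varphi(b)\qquad(b\ge0).
\end{equation}
Since $1/3\le e^{-\lambda z}\le1$ on $[0,1]$, we also have
\begin{equation}\label{eq:phi}
b\varphi(b)\le1\quad(b\ge0),\qquad(b-1)\bigl(\varphi(b-1)-\varphi(b)\bigr)\le\frac1b\le3\varphi(b)\quad(b\ge2).
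\end{equation}

The following is our key lemma.

\begin{lem}\label{lem:hardy}
For every swap $p$, every $\ell\in\{1,\ldots,n\}$, and every $h:\Omega_p\to\R$,
\[
\eta\,\cE_p(h)+\sum_\tau a_{W_\ell}(\tau)h(\tau)^2\ge\kappa\|h\|^2.
\]
\end{lem}

\begin{proof}
Introduce a new index $0$ and put $W_0\coloneqq W_\ell$. (If $\ell\in J$, this set now has two indices.) For $\tau\in\Omega_p$, define a square matrix $B=B(\tau)$ indexed by $J\cup\{0\}$, with $B_{k0}\coloneqq0$ and
\[
B_{kj}\coloneqq\frac1\kappa\sum_{w\in W_k\cap N(\tau_j)}\varphi(b_w(\tau))\qquad(j\in J).
\]
Every entry is at most $m\varphi(1)/\kappa$. The sets $W_k$ with $k\in J$ are disjoint, so $\sum_{k\in J}B_{kj}\le\lambda\varphi(1)=1-e^{-\lambda}$. As column $0$ vanishes, induction shows that every entry of $B^t$ is at most $(1-e^{-\lambda})^{t-1}m\varphi(1)/\kappa$. Hence $K\coloneqq\sum_{t\ge1}B^t$ converges, and all its entries are at most
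\[
\frac{e^\lambda-1}\lambda\cdot\frac m\kappa\le\delta\coloneqq\frac{6m}q.
\]
Let $\theta=\theta(\tau)$ be row $0$ of $I+K=(I-B)^{-1}$. Then
\[
\theta_0=1,\qquad\theta_j=(\theta B)_j\in[0,\delta]\quad(j\in J).
\]
We apply Lemma \ref{lem:flow} with these weights, noting that $\zeta\coloneqq\delta/\eta=2880m/q<0.003$. It suffices to show that $a_{W_0}+\Out-\In\ge\kappa$ at each $\tau$.

Fix $\tau$, write $b_w=b_w(\tau)$, and define
\[
\Theta\coloneqq\sum_k\theta_k,\qquad F\coloneqq\sum_k\theta_k\,a_{W_k}(\tau),\qquad P\coloneqq\sum_k\theta_k\sum_{w\in W_k}\lambda\varphi(b_w+1),
\]
where $k$ runs over $J\cup\{0\}$. Note that $F,P\le q\Theta$ and $F\le a_{W_0}+\Out$. Since $\sum_{w\in W_k}b_w\varphi(b_w)=\kappa\sum_{j\in J}B_{kj}$, equation \eqref{eq:stein} gives the identity
\begin{equation}\label{eq:balance}
F-P=(q-2m)e^{-\lambda}\Theta-\kappa(\Theta-1).
\end{equation}

We now show that $\In$ is at most $P$, up to small errors. Fix $j\in J$ and $v\in A_j^p(\tau)$, and use primes for quantities evaluated at $\tau^v$. From $\theta'(I-B')=\theta(I-B)$ we get $\theta'-\theta=\theta(B'-B)(I+K')$. Since $\theta_j=(\theta B)_j$, coordinate $j$ of this reads
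\[
\theta'_j=(\theta B')_j+\sum_{l\in J}\bigl(\theta(B'-B)\bigr)_l\,K'_{lj}.
\]
The term $l=j$ is at most $\delta(\theta B')_j$. For $l\ne j$, the entries $B_{kl}$ and $B'_{kl}$ are sums over the same vertices $w$. The summand of $w$ increases only if $b'_w=b_w-1$, which requires $w\in N(\tau_j)$. Such a $w$ appears for exactly $b_w-1$ indices $l\ne j$. So \eqref{eq:phi} gives $\sum_{l\ne j}\max\{B'_{kl}-B_{kl},0\}\le3B_{kj}$ for each $k$. We conclude that
\begin{equation}\label{eq:perturb}
\theta_j(\tau^v)\le(1+\delta)\bigl(\theta B(\tau^v)\bigr)_j+3\delta\theta_j.
\end{equation}

Next we sum the main term of \eqref{eq:perturb}:
\[
\sum_{j\in J}\sum_{v\in A^p_j(\tau)}\bigl(\theta B(\tau^v)\bigr)_j=\frac1\kappa\sum_k\theta_k\sum_{w\in W_k}\ \sum_{j\in J}\ \sum_{v\in A_j^p(\tau)\cap N(w)}\varphi(b_w(\tau^v)).
\]
Fix $w$. If $\tau_j\notin N(w)$, then $b_w(\tau^v)=b_w+1$, and there are at most $\Delta$ such pairs $(j,v)$. If $\tau_j\in N(w)$, then $b_w(\tau^v)=b_w$, and there are at most $mb_w$ such pairs. By \eqref{eq:phi}, the two innermost sums total at most $\Delta\varphi(b_w+1)+m$. Since $q/\kappa\le3$, the displayed expression is at most $P+3m\Theta$. Therefore
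\[
\In\le\frac{(1+\delta)(P+3m\Theta)+3\delta\,\Out}{1-\zeta}\le(1+3\zeta)P+4m\Theta+4\zeta\,\Out.
\]
Combining this with \eqref{eq:balance}, we obtain
\begin{align*}
a_{W_0}+\Out-\In&\ge(1-4\zeta)F-(1+3\zeta)P-4m\Theta\\
&\ge\kappa+\bigl(qe^{-\lambda}-\kappa-7\zeta q-6m\bigr)\Theta.
\end{align*}
Here $7\zeta q+6m=20166m$, so the right-hand side is at least $\kappa$ by \eqref{eq:slack}.
\end{proof}

We deduce that a function concentrated on transversals with few free vertices in $W_\ell$ has a large Dirichlet form.

\begin{lem}\label{lem:tail}
For $p,\ell,h$ as in Lemma \ref{lem:hardy},
\[
q\sum_{\tau:\,a_{W_\ell}(\tau)\le0.3q}h(\tau)^2\le\frac18\,\cE_p(h)+113m\|h\|^2.
\]
\end{lem}

\begin{proof}
Write $a=a_{W_\ell}$. Let $\chi(\tau)$ equal $1$ if $a(\tau)\le0.3q$, equal $0$ if $a(\tau)\ge q/3$, and be linear in $a(\tau)$ in between. Since $\kappa-q/3\ge q/30$, Lemma \ref{lem:hardy} gives $q\|\chi h\|^2\le30\eta\,\cE_p(\chi h)$.

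Write each edge as $\tau\tau^v$ with $a(\tau)\ge a(\tau^v)$. Then $a(\tau)-a(\tau^v)\le|N(v)\cap W_\ell|$, so this edge contributes to $\cE_p(\chi h)$ at most
\[
2\bigl(h(\tau)-h(\tau^v)\bigr)^2+2(30/q)^2\,|N(v)\cap W_\ell|^2\,h(\tau)^2.
\]
Also $\sum_v|N(v)\cap W_\ell|^2\le m\Delta q\le mq^2$. Thus $\cE_p(\chi h)\le2\cE_p(h)+1800m\|h\|^2$, and the lemma follows because $30\eta=1/16$.
\end{proof}

\subsection{Conflicting swaps}

In a product $\nabla_uf\,\nabla_vf$, each factor depends on both an entering and a leaving vertex. When the local degree is small, the two leaving vertices are nearly independent, and averaging over them saves a factor of $2$.

\begin{lem}\label{lem:cross}
For every $f:\Omega\to\R$, we have $R(f)\ge-\bigl(\Delta+8\sqrt{mq}\bigr)\cE(f)-\frac12S(f)$.
\end{lem}

\begin{proof}
Put $\varepsilon\coloneqq5m/q$. A \emph{conflict} is a triple $(u,v,\rho)$, where $u\in V_i$ and $v\in V_j$ are adjacent, and $\rho$ is an independent transversal of the other $n-2$ classes at which $u$ and $v$ are free. For a conflict, put
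\[
X\coloneqq A_i(\rho)-N(v),\qquad Y\coloneqq A_j(\rho)-N(u),\qquad Z\coloneqq\{(s,t)\in X\times Y:t\notin N(s)\}.
\]
The sets $\sigma=\rho\cup\{s,t\}$ with $(s,t)\in Z$ are exactly the members of $\Omega$ extending $\rho$ at which $u$ and $v$ are free. View $\alpha\coloneqq\nabla_uf(\sigma)$ and $\beta\coloneqq\nabla_vf(\sigma)$ as functions on $Z$. Then $R(f)$ is the sum of $\sum_Z\alpha\beta$ over all conflicts. Note that $\alpha(s,t)=\pm f_{\{s,u\}}(\rho\cup\{t\})$, with a sign that does not depend on $t$.

We will define numbers $Q(u,v,\rho)$ such that
\begin{equation}\label{eq:Q}
2\sum_Z\alpha\beta\ge-Q(u,v,\rho)-Q(v,u,\rho).
\end{equation}
It follows that $-R(f)$ is at most the sum of $Q$ over all conflicts. Call a conflict \emph{good} if $|X|,|Y|\ge q/4$, and \emph{bad} otherwise. This is symmetric in $u$ and $v$.

\medskip\noindent\emph{Bad conflicts.}
Here take $Q(u,v,\rho)\coloneqq\sum_Z\alpha^2$, which satisfies \eqref{eq:Q}. Consider a term $\alpha^2=f_p(\tau)^2$, where $p=\{s,u\}$ and $\tau=\rho\cup\{t\}$. We have $a_{W^p_i}(\tau)\le|X|+m$ and $a_{W^p_j}(\tau)\le|Y|$, so one of these two numbers is at most $0.3q$. The term is determined by $(p,u,v,\tau)$, and for each $p$ there are at most $2\Delta$ choices of $u\in p$ and $v\in N(u)$. For each choice, apply Lemma \ref{lem:tail} to $f_p$ with $\ell=c(u)$ and with $\ell=c(v)$. Since $4\Delta\le2q$, this gives
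\begin{equation}\label{eq:bad}
\sum_{\text{bad}}Q\le\frac14S(f)+226m\,\cE(f).
\end{equation}

\medskip\noindent\emph{Good conflicts.}
Every row and every column of $X\times Y$ has at least $q/5$ elements in $Z$ and at most $m$ elements in $\overline Z\coloneqq(X\times Y)-Z$. Let $\E$ denote the average over $Z$, and put
\[
\alpha_1\coloneqq\E[\alpha\mid s],\qquad\alpha_2\coloneqq\alpha-\alpha_1,\qquad\beta_1\coloneqq\E[\beta\mid t],\qquad\beta_2\coloneqq\beta-\beta_1.
\]
Let $\bar\beta$ be the uniform average of $\beta_1$ over $Y$. The product $(\alpha_1-\E\alpha)(\beta_1-\bar\beta)$ sums to zero over $X\times Y$, so
\[
\E[\alpha_1\beta_1]-\E\alpha\,\E\beta=-\frac1{|Z|}\sum_{\overline Z}(\alpha_1-\E\alpha)(\beta_1-\bar\beta).
\]
The row and column counts give
\[
\sum_{\overline Z}(\alpha_1-\E\alpha)^2\le\varepsilon|Z|\,\E\alpha^2,\qquad\sum_{\overline Z}(\beta_1-\bar\beta)^2\le m\sum_{t\in Y}\beta_1(t)^2\le\varepsilon|Z|\,\E\beta^2.
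\]
Hence $2\,|\E[\alpha_1\beta_1]-\E\alpha\,\E\beta|\le\varepsilon(\E\alpha^2+\E\beta^2)$. Now write $\alpha\beta=\alpha_1\beta_1+\beta\alpha_2+\alpha_1\beta_2$, and apply $2|xy|\le\sqrt\varepsilon\,x^2+y^2/\sqrt\varepsilon$ to the last two products. This shows that \eqref{eq:Q} holds with
\[
Q(u,v,\rho)\coloneqq|Z|(\E\alpha)^2+2\sqrt\varepsilon\sum_Z\alpha^2+\frac1{\sqrt\varepsilon}\sum_Z\alpha_2^2.
\]
We sum each of the three terms over the good conflicts.

For the first term, let $M_i(\sigma)$ and $\Var_i(\sigma)$ be the mean and variance of $f(\sigma^w)$ for uniform $w\in A_i(\sigma)$. These satisfy
\begin{equation}\label{eq:var}
\sum_\sigma\sum_i\sum_{u\in A_i(\sigma)}\bigl(f(\sigma^u)-M_i(\sigma)\bigr)^2=\sum_\sigma\sum_i|A_i(\sigma)|\Var_i(\sigma)=\cE(f).
\end{equation}
Given $t$, the vertex $s$ is uniform on $X_t\coloneqq A_i(\sigma)-N(v)$. Thus $\E[\alpha\mid t]=f(\sigma^u)-M_i(\sigma)+d$, where
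\[
d=\frac1{|X_t|}\sum_{w\in A_i(\sigma)-X_t}\bigl(f(\sigma^w)-M_i(\sigma)\bigr).
\]
This sum has at most $m$ terms, and $|X_t|\ge q/5$. By Cauchy--Schwarz, $d^2\le m|A_i(\sigma)|\Var_i(\sigma)/|X_t|^2\le2\varepsilon\Var_i(\sigma)$. Therefore
\[
|Z|(\E\alpha)^2\le\sum_Z\bigl(\E[\alpha\mid t]\bigr)^2\le\sum_Z\Bigl((1+\sqrt\varepsilon)\bigl(f(\sigma^u)-M_i(\sigma)\bigr)^2+4\sqrt\varepsilon\,\Var_i(\sigma)\Bigr).
\]
Each pair $(\sigma,u)$ occurs with at most $\Delta$ vertices $v$. By \eqref{eq:var}, the first terms total at most $(1+5\sqrt\varepsilon)\Delta\cE(f)$.

By the same multiplicity bound, the second terms total at most $2\sqrt\varepsilon\cdot2\Delta\cE(f)$.

For the third term, put $Y_s\coloneqq Y-N(s)$, so that $|Y_s|\ge q/5$. Then
\[
\sum_Z\alpha_2^2=\sum_{s\in X}\frac1{|Y_s|}\sum_{\{t,t'\}\subseteq Y_s}\bigl(f_{\{s,u\}}(\rho\cup\{t\})-f_{\{s,u\}}(\rho\cup\{t'\})\bigr)^2.
\]
Each square is the term of one edge in $\cE_p(f_p)$, with $p=\{s,u\}$. That edge determines $\rho$ and $j$, which leaves two choices of $u\in p$ and at most $m$ choices of $v\in N(u)\cap V_j$. So the third terms total at most $\varepsilon^{-1/2}\cdot\frac5q\cdot2m\,S(f)=2\sqrt\varepsilon\,S(f)$.

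\medskip
Adding these three bounds to \eqref{eq:bad}, we obtain
\[
-R(f)\le\bigl(\Delta+9\sqrt\varepsilon\,\Delta+226m\bigr)\cE(f)+\bigl(\tfrac14+2\sqrt\varepsilon\bigr)S(f).
\]
Since $\Delta\le q/e$ and $m\le10^{-6}q$, we have $9\sqrt\varepsilon\,\Delta\le7.5\sqrt{mq}$, $226m\le0.5\sqrt{mq}$, and $2\sqrt\varepsilon\le1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Combine Lemmas \ref{lem:bochner} and \ref{lem:cross}, and then apply Lemma \ref{lem:hardy} to each $f_p$ with $\ell=c(p)$. This gives
\begin{align*}
\|\mathcal Lf\|^2&\ge\sum_p\Bigl(\tfrac12\cE_p(f_p)+\sum_\tau a_{V_{c(p)}}(\tau)f_p(\tau)^2\Bigr)-\bigl(\Delta+8\sqrt{mq}\bigr)\cE(f)\\
&\ge\bigl(\kappa-\Delta-8\sqrt{mq}\bigr)\cE(f).
\end{align*}
We have $\kappa-\Delta\ge q\sqrt\xi/(2e)$ and $8\sqrt{mq}\le0.008\,q\sqrt\xi$. As $\frac1{2e}-0.008>\frac16$ and $q\sqrt\xi=\sqrt{q(q-e\Delta)}$, the theorem follows.
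\end{proof}

\section{Slow mixing and hardness below the threshold}\label{sec:lower}

In this section, we prove Theorem \ref{thm:lower}. Below the threshold, a gadget of constant size can block a vertex with probability arbitrarily close to $1$. This lets us simulate the hard-core model at arbitrarily large fugacity.

\subsection{A blocking gadget}

A \emph{gadget of depth $0$} at a vertex $w$ is empty. A \emph{gadget of depth $t+1$} at $w$ consists of $\Delta$ new classes of size $q$, together with further gadgets. In each new class, one \emph{special} vertex is joined to $w$, and each of the other $q-1$ \emph{ordinary} vertices receives its own gadget of depth $t$.

Let $Z_t$ be the number of independent transversals of the classes in a gadget of depth $t$, and let $y_t>0$ be the fraction of them at which $w$ is free. Put $z_t\coloneqq(q-1)y_t$.

\begin{lem}\label{lem:gadget}
Under the assumptions of Theorem \ref{thm:lower}, we have $z_t\to0$.
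\end{lem}

\begin{proof}
Consider one class with its $q-1$ gadgets of depth $t$. It has $Z_t^{q-1}$ independent transversals using the special vertex, and $z_tZ_t^{q-1}$ using an ordinary vertex. Hence $y_{t+1}=(z_t/(1+z_t))^\Delta$. The function $z^{\Delta-1}/(1+z)^\Delta$ is maximized at $z=\Delta-1$, so
\[
\frac{z_{t+1}}{z_t}=(q-1)\frac{z_t^{\Delta-1}}{(1+z_t)^\Delta}\le(q-1)\frac{(\Delta-1)^{\Delta-1}}{\Delta^\Delta}<1.\qedhere
\]
\end{proof}

The critical value $(\Delta-1)^{\Delta-1}/\Delta^\Delta$ of $1/(q-1)$ is Shearer's threshold for the local lemma \cite{She}, which arises from a similar tree recursion.

Given a cubic graph $H$ and a depth $t$, define $(G,\cV)$ as follows. Start with $H$. Place each vertex of $H$ in its own class together with $q-1$ new ordinary vertices, and attach a gadget of depth $t$ to each of these. Then $G$ has maximum degree at most $\Delta$ and local degree $1$. For fixed $t$, the number $n$ of classes is a constant multiple of $|V(H)|$. By the count in Lemma \ref{lem:gadget}, every independent set $U$ of $H$ satisfies
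\begin{equation}\label{eq:hardcore}
|\{\sigma\in\Omega:\sigma\cap V(H)=U\}|=M\Lambda^{|U|},\qquad\text{where }\Lambda\coloneqq\frac1{z_t},\quad M\coloneqq\bigl(z_tZ_t^{q-1}\bigr)^{|V(H)|}.
\end{equation}
By choosing $t$, we can make $\Lambda$ exceed any given constant.

The graph $\RG(G,\cV)$ is connected. Indeed, from any $\sigma\in\Omega$ we can move each class to a fixed ordinary vertex, working from the deepest classes upward.

The pair $(G,\cV)$ also comes from a list coloring instance. Contract each class to a vertex, and let its list be the set of components of $G$ that meet the class. The $q$ vertices of a class lie in distinct components. Two adjacent classes share exactly one color, namely the component containing the unique edge between them. So the proper list colorings correspond to the members of $\Omega$, with the same Glauber dynamics, and the color degree is at most $\Delta$.

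\subsection{Proof of Theorem \ref{thm:lower}}

For (a), let $H$ be a cubic bipartite graph with sides $H_1,H_2$ of size $k$ and second largest eigenvalue at most $2\sqrt2$. Such graphs exist for infinitely many $k$ \cite{MSS}. If an independent set has $xk$ vertices on each side, the expander mixing lemma gives $3x^2\le2\sqrt2\,x(1-x)$, and so $x<0.49$.

Fix $t$ with $\Lambda\ge8^{50}$. Split $\Omega$ into $\Omega_+,\Omega_0,\Omega_-$ according to the sign of $|\sigma\cap H_1|-|\sigma\cap H_2|$. By \eqref{eq:hardcore},
\[
|\Omega_0|\le4^kM\Lambda^{0.98k}\le2^{-k}M\Lambda^k\le2^{-k}\min\{|\Omega_+|,|\Omega_-|\}.
\]
One step changes the difference by at most $1$, so the chain can leave $\Omega_+$ or $\Omega_-$ only by entering $\Omega_0$. The smaller of these two sets thus has bottleneck ratio at most $2^{-k}$. Hence the mixing time is at least $2^k/4$ \cite[Chapter 7]{LP}, which proves (a).

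For (b) and (c), we use the following known result \cite{AK,CC}: there is $\gamma>0$ such that it is NP-hard to approximate the independence number $\alpha(H)$ of a cubic graph on $k$ vertices within additive error $\gamma k$. Fix $t$ with $\log\Lambda\ge2/\gamma$. By \eqref{eq:hardcore},
\[
\Lambda^{\alpha(H)}\le|\Omega|/M\le2^k\Lambda^{\alpha(H)}.
\]
So an estimate of $|\Omega|$ within a factor $e^k$ determines $\alpha(H)$ within $2k/\log\Lambda\le\gamma k$, which proves (b). Also, a uniform $\sigma\in\Omega$ has $|\sigma\cap V(H)|<\alpha(H)-\gamma k$ with probability at most $2^k\Lambda^{-\gamma k}\le e^{-k}$. A sampler as in (c) would therefore give $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$. \qed

\section{Counting and coloring applications}\label{sec:appl}

\subsection{Sampling and approximate counting}

\begin{cor}\label{cor:algo}
Under the assumptions of Theorem \ref{thm:sharp} or Theorem \ref{thm:general}, the Glauber dynamics is within total variation distance $\varepsilon$ of uniform after
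\[
\Bigl\lceil\frac{|V|}{\gap(G,\cV)}\Bigl(\sum_i\log|V_i|+\log\frac1\varepsilon\Bigr)\Bigr\rceil
\]
steps, from any starting state. Moreover, there are an approximate uniform sampler for $\Omega$ and an FPRAS for $|\Omega|$. Their running times are bounded by fixed polynomials in $|V|$ and the inverse error.
\end{cor}

In particular, if all classes have size $q\ge5\Delta$, the mixing time is $O(n^2\log q)$. The same bound holds for $q\ge(e+\varepsilon)\Delta+10^6m$, for any fixed $\varepsilon>0$.

\begin{proof}
The eigenvalues of $\mathcal L_i$ are at most $|V_i|$, so $I-\mathcal L/|V|$ is positive semidefinite. The first claim is then the standard spectral bound \cite[Chapter 12]{LP}, with $|\Omega|\le\prod_i|V_i|$.

Let $\Omega^{(k)}$ be the set of independent transversals of $V_1,\ldots,V_k$, with $\Omega^{(0)}=\{\emptyset\}$. These subinstances inherit the hypotheses. The ratio $|\Omega^{(k)}|/|\Omega^{(k-1)}|$ is the mean of $a_{V_k}$ over $\Omega^{(k-1)}$, and we claim that it is at least $1/4$. Take the first $k$ classes and add two isolated vertices to $V_k$. They form a swap $p$ with $\Omega_p=\Omega^{(k-1)}$. Lemma \ref{lem:hardy-general} or \ref{lem:hardy} with $h\equiv1$ shows that the mean of $a_{V_k}+2$ is at least $4q/7-3\Delta/5\ge79/35$ or at least $\kappa$, respectively. Both exceed $9/4$.

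Now proceed by induction on $k$. Given one member of $\Omega^{(k-1)}$, we can sample almost uniformly from $\Omega^{(k-1)}$ by the Glauber dynamics. Since $a_{V_k}$ lies in $[0,|V|]$ and has mean at least $1/4$, polynomially many samples suffice, with high probability, to estimate its mean within relative error $\varepsilon/(3n)$. They also supply a sample with $a_{V_k}>0$, which extends to a starting state in $\Omega^{(k)}$. The product of the $n$ estimates approximates $|\Omega|$, and the last starting state gives the sampler.
\end{proof}

\subsection{List colorings and rainbow matchings}

\begin{proof}[Proof of Theorem \ref{thm:list}]
Given $(H,L)$, take the classes $\{x\}\times L(x)$ for $x\in V(H)$, and join $(x,a)$ to $(y,a)$ whenever $xy\in E(H)$. The independent transversals are the proper $L$-colorings. The maximum degree is the color degree, and the local degree is at most $1$. So (a) follows from Theorem \ref{thm:sharp} and Corollary \ref{cor:algo} with $C=10^6$, and (b) follows from Theorem \ref{thm:lower}.
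\end{proof}

Correspondence colorings are exactly the independent transversals of pairs with local degree at most $1$, so Theorem \ref{thm:list} holds for them as well.

Full rainbow matchings of an edge-partitioned $r$-uniform hypergraph are independent transversals of its line graph. If the hypergraph has maximum degree $\Delta$, the line graph has maximum degree at most $r\Delta$. If each class is a matching, as in list edge-coloring, the local degree is at most $r$. Thus Corollary \ref{cor:algo} applies to full rainbow matchings when the classes have size at least $5r\Delta$, and also when they are matchings of size at least $r(e\Delta+10^6)$.

\section{Conclusion}

For local degree $o(\Delta)$, we showed that both rapid mixing and efficient approximate counting of independent transversals begin at class size $(e+o(1))\Delta$, the latter assuming $\mathrm{NP}\ne\mathrm{RP}$. This is well above the thresholds for existence and connectivity. Our lower bound uses local degree $1$, and we do not know whether a large local degree can make sampling harder.

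\begin{prob}
Determine whether $|V_i|\ge(e+o(1))\Delta$ implies rapid mixing with no assumption on the local degree.
\end{prob}

\begin{prob}
For list colorings with fixed color degree $\Delta\ge3$, decide whether the threshold is exactly $1+\Delta^\Delta/(\Delta-1)^{\Delta-1}$.
\end{prob}

\begin{prob}
For fixed $\Delta$ and fixed class size satisfying Theorem \ref{thm:sharp} or \ref{thm:general}, decide whether the mixing time is $O(n\log n)$.
\end{prob}

\end{document}
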